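\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lb}{\lambda}
\newcommand{\der}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}

\begin{document}
\title{{\bf Entire area-minimizing graphs in Heisenberg groups and the Bernstein problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every Heisenberg group $\H^n$ with $n\geq2$ we construct a smooth entire intrinsic graph that minimizes the horizontal perimeter and is not a vertical hyperplane. This answers the sub-Riemannian Bernstein problem in the remaining cases $n=2,3,4$: the Bernstein theorem for intrinsic graphs holds in $\H^1$ and in no other Heisenberg group. The example has no characteristic points, is also an entire graph in the vertical direction, and is asymptotic to a hyperbolic paraboloid. As applications, minimizers without characteristic points satisfy no interior curvature estimate when $n\geq2$, and the Bernstein property fails in every group of Heisenberg type other than $\H^1$.
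\end{abstract}

\tableofcontents

\section{Introduction}

A point of a submanifold of the Heisenberg group $\H^n$ is called characteristic if the tangent space there is horizontal, and transverse otherwise. Magnani \cite{Mag} showed that intrinsic dilations centred at a transverse point magnify a $C^1$ submanifold to a vertical subgroup. He deduced an integral formula for the spherical Hausdorff measure and a lower semicontinuity theorem, and he pointed to the Plateau problem as a natural application. For hypersurfaces this measure is a multiple of the horizontal perimeter, and the blow-up limits are the vertical hyperplanes.

Two other classical questions on this measure have recently advanced: see \cite{AY} for the vector-valued coarea formula and \cite{CKL1}, \cite{CKL2} for Pansu's isoperimetric conjecture. Our subject is the global behaviour of minimizers.

The natural non-parametric hypersurfaces of $\H^n$ are the {\em intrinsic graphs} \cite{FSSC}. Let $X_1$ be a horizontal left invariant unit vector field and let $\W$ be the vertical hyperplane through the origin orthogonal to it. The entire intrinsic graph of $\phi:\W\to\R$ is
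\[
\Sigma_\phi=\{w\cdot\exp(\phi(w)X_1)\mid w\in\W\}.
\]
If $\phi$ is $C^1$, then all points of $\Sigma_\phi$ are transverse, so the graph looks like a vertical hyperplane at small scales. The Bernstein problem, in the form given by Barone Adesi, Serra Cassano and Vittone \cite{BSV}, asks whether minimality makes this picture global.

\medskip
\noindent
{\em If $\phi\in C^2(\W)$ and $\Sigma_\phi$ minimizes the horizontal perimeter, must $\Sigma_\phi$ be a vertical hyperplane?}
\medskip

In $\H^1$ the answer is positive \cite{BSV}. It remains so for complete stable surfaces without characteristic points \cite{DGNP}, \cite{HRR}, and under weaker regularity \cite{GR}, \cite{NS}. The minimal surface equation alone does not suffice \cite{DGN}, and some regularity is needed \cite{MSV}. For $n\geq5$ the answer is negative, because the vertical cylinder over a Bombieri--De Giorgi--Giusti graph \cite{BDG} in $\R^{2n}$ is a minimizer \cite{BSV}. By the Euclidean Bernstein theorem there is no such cylinder for $n\leq4$. The cases $n=2,3,4$ were left open in \cite{BSV} and, to our knowledge, have remained so. The closest result we know is due to Giovannardi, Pinamonti and Verzellesi \cite{GPV}, who obtain a positive answer in $\H^2$ under additional structural assumptions.

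Our main result is that the answer is negative as soon as $n\geq2$. We write $(x,y,t)\in\R^n\times\R^n\times\R$ for the standard coordinates and $\delta_\lb$ for the intrinsic dilations. Precise definitions are in Section~\ref{basic}.

\begin{The}[Entire minimizing graphs]\label{main}
For every $n\geq2$ there is $\phi\in C^\infty(\W)$ whose intrinsic graph $\Sigma\subset\H^n$ has the following properties.
\begin{enumerate}
\item $\Sigma$ bounds a minimizer of the horizontal perimeter in $\H^n$.
\item $\Sigma$ is nowhere tangent to $\der_t$. It is the graph $t=U(x,y)$ of a smooth function on all of $\R^{2n}$, and it has no characteristic points.
\item In polarized coordinates, $\phi$ is globally Lipschitz for the Euclidean distance.
\item As $\lb\to+\infty$, the dilates $\delta_{1/\lb}\Sigma$ converge locally uniformly to the hyperbolic paraboloid $\{t+\lan x,y\ran=0\}$.
\end{enumerate}
\end{The}

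Together with the theorem of \cite{BSV} in $\H^1$, this decides every dimension.

\begin{Cor}[Bernstein problem]\label{bern}
Every entire $C^2$ intrinsic graph of $\H^n$ that minimizes the horizontal perimeter is a vertical hyperplane if and only if $n=1$.
\end{Cor}

Minimizers are stable, so the Bernstein property for complete stable hypersurfaces without characteristic points also fails for every $n\geq2$. In particular, the structural assumptions of \cite{GPV} cannot simply be dropped. Property 2 contrasts with $\H^1$, where every entire $C^2$ minimal graph $t=U(x,y)$ has a characteristic point \cite{CHMY}.

Let us explain where the example comes from. The hypersurface $t+\lan x,y\ran=2u(x)$ is minimal when
\begin{equation}\label{eqdiv}
\dv\bigg(\frac{\nabla u}{\sqrt{|\nabla u|^2+|x|^2}}\bigg)=0\quad\mbox{in }\R^n.
\end{equation}
The solution $u=0$ gives the paraboloid, a minimizing cone whose characteristic set lies over $x=0$. The linearized equation $\dv(|x|^{-1}\nabla u)=0$ has the solution $x_1|x|^p$, where $p$ is the positive root of
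\begin{equation}\label{root}
p^2+(n-1)p=1.
\end{equation}
Dilations give $u$ weight two, and $1+p<2$ exactly when $n\geq2$. In that case the perturbation is negligible at infinity and dominant near $x=0$, where it can remove the characteristic set. The next theorem shows that it does. We write $x=(x_1,x')$ and denote by $\nabla'$ the gradient in $x'$.

\begin{The}[Entire solution]\label{entire}
Let $n\geq2$ and let $p>0$ be given by (\ref{root}). There is exactly one $u\in C^2(\R^n)$ that solves
\begin{equation}\label{eqpoly}
(|\nabla u|^2+|x|^2)\Delta u-\nabla^2u(\nabla u,\nabla u)-\lan x,\nabla u\ran=0
\end{equation}
and satisfies, for some constant $C$,
\begin{equation}\label{asymp}
\big|u(x)-x_1|x|^p\big|\leq C|x_1|\quad\mbox{for every }x\in\R^n.
\end{equation}
This solution is $C^\infty$, and there is $c>0$ such that
\begin{equation}\label{mono}
\der_{x_1}u\geq c\quad\mbox{and}\quad|\nabla'u|\leq\der_{x_1}u\quad\mbox{in }\R^n.
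\end{equation}
\end{The}

The heart of the matter is the first inequality in (\ref{mono}), which makes the hypersurface an intrinsic graph. Equation (\ref{eqpoly}) is not translation invariant and degenerates at the origin, so the usual sliding and Hopf arguments do not apply. We use instead a barrier that reaches the origin, followed by three maximum principles, each of which supplies the sign needed in the next.

Building entire minimal graphs from barriers and from Jacobi fields on a cone is an idea of Bombieri, De Giorgi and Giusti \cite{BDG} and of Simon \cite{Sim}. The Riemannian approximation of graphs $t=U(x,y)$ goes back to Pauls \cite{Pau} and to Cheng, Hwang and Yang \cite{CHY}. For $n=1$ one has $p=1$, and $x|x|$ gives the non-smooth minimizer of Monti, Serra Cassano and Vittone \cite{MSV}, the closest relative of our example. Besides classical elliptic theory, the construction uses one external result, a regularity theorem of Capogna, Citti and Manfredini \cite{CCM}.

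The paper is organized as follows. Section~\ref{basic} fixes the setting and derives the equation. Section~\ref{barriers} constructs the barriers. In Section~\ref{approx} we solve an elliptic approximation in balls and prove the monotonicity estimates. Section~\ref{limit} contains the proof of Theorem~\ref{entire}. In Section~\ref{applications} we prove Theorem~\ref{main} and give the applications to curvature estimates and to other stratified groups.

\section{Basic notions}\label{basic}

We identify $\H^n$ with $\R^n\times\R^n\times\R$, with the product
\[
(x,y,t)\cdot(\xi,\eta,s)=\big(x+\xi,\;y+\eta,\;t+s+\lan x,\eta\ran-\lan y,\xi\ran\big)
\]
and the dilations $\delta_\lb(x,y,t)=(\lb x,\lb y,\lb^2t)$. Lebesgue measure is a Haar measure. The left invariant fields $X_i=\der_{x_i}-y_i\der_t$ and $Y_i=\der_{y_i}+x_i\der_t$ form an orthonormal frame of the horizontal subbundle. A {\em vertical hyperplane} is an affine hyperplane parallel to $\der_t$.

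\begin{Def}[Polarized coordinates]{\rm
These are the coordinates $(x,y,\tau)$, where $\tau=(t+\lan x,y\ran)/2$. In them
\[
X_i=\der_{x_i},\qquad Y_i=\der_{y_i}+x_i\der_\tau,\qquad
\delta_\lb(x,y,\tau)=(\lb x,\lb y,\lb^2\tau).
\]
The subgroup $\W=\{x_1=0\}$ has coordinates $(x',y,\tau)$, and the intrinsic graph of $\phi$ is $\{x_1=\phi(x',y,\tau)\}$.
}\end{Def}

We use polarized coordinates from now on. The horizontal gradient of a function $F$ is $\nabla_HF=\sum_i(X_iF)X_i+(Y_iF)Y_i$. The divergence of a horizontal field $V=\sum_iV_iX_i+V_{n+i}Y_i$ is $\sum_iX_iV_i+Y_iV_{n+i}$.

\begin{Def}[Perimeter minimizer]{\rm
The horizontal perimeter of a measurable set $E$ in an open set $\Omega$ is
\[
P_E(\Omega)=\sup\Big\{\int_E\dv V\;\Big|\;V\in C^1_c(\Omega)\mbox{ horizontal},\ |V|\leq1\Big\}.
\]
A set $E$ of locally finite perimeter is a {\em minimizer} if $P_E(\Omega)\leq P_{E'}(\Omega)$ whenever $\Omega$ is bounded and open and $E\triangle E'$ is relatively compact in $\Omega$.
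}\end{Def}

When the perimeter is locally finite, $P_E$ extends to a Radon measure. These definitions make sense in any stratified group with a scalar product on its first layer, and so does the following standard lemma; compare \cite{BSV}, \cite{CHY}.

\begin{Lem}[Calibration]\label{calib}
Let $F$ be smooth on the whole group, with $\nabla_HF\neq0$ everywhere. If $\nu=\nabla_HF/|\nabla_HF|$ has zero divergence, then $E=\{F<0\}$ is a minimizer.
\end{Lem}
{\sc Proof}.
Let $E'$ be a competitor in $\Omega$. Choose $\chi\in C_c^\infty(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ near the closure of $E\triangle E'$. Since $\dv(\chi\nu)=0$ on $E\triangle E'$, we have
\[
\int\chi\,dP_E=\int_E\dv(\chi\nu)=\int_{E'}\dv(\chi\nu)\leq\int\chi\,dP_{E'}.
\]
The measures $(1-\chi)P_E$ and $(1-\chi)P_{E'}$ coincide, and the claim follows. $\Box$

\medskip
For $\ep>0$, let $g_\ep$ be the Riemannian metric for which $X_i,Y_i,\ep\der_\tau$ are orthonormal. These fields are divergence free. The mean curvature of a hypersurface is the divergence of any unit extension of its normal. For an intrinsic graph, extend the normal so that its components do not depend on $x_1$. Then the graph is minimal for $g_\ep$ if and only if
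\begin{equation}\label{grapheq}
\sum_{\alpha=1}^{2n}Z_\alpha\bigg(\frac{Z_\alpha\phi}{\sqrt{1+|Z\phi|^2}}\bigg)=0,
\qquad |Z\phi|^2=\sum_\alpha(Z_\alpha\phi)^2,
\end{equation}
where $Z_1,\ldots,Z_{2n}$ are the fields
\[
X_2,\ldots,X_n,\quad\der_{y_1}+\phi\,\der_\tau,\quad Y_2,\ldots,Y_n,\quad\ep\der_\tau .
\]
The main theorem of \cite{CCM} says that Lipschitz vanishing viscosity solutions of the minimal surface equation are smooth when $n\geq2$. Explicitly, it reads as follows.

\begin{The}[Capogna--Citti--Manfredini]\label{ccm}
Let $n\geq2$, let $D\subset\W$ be open and let $\ep_j\to0^+$. Let $\phi^{(j)}\in C^\infty(D)$ solve (\ref{grapheq}) with $\ep=\ep_j$. Suppose that the functions $\phi^{(j)}$ and their Euclidean gradients are locally bounded uniformly in $j$, and that $\phi^{(j)}\to\phi$ locally uniformly. Then $\phi\in C^\infty(D)$.
\end{The}

Next consider a hypersurface $\{\tau=u(x)\}$. We write $r=|x|$ and $\rho=|x'|$, and subscripts on functions of $x$ denote partial derivatives. For $\ep\geq0$, set
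\[
W=\sqrt{|\nabla u|^2+r^2+\ep^2}.
\]
In the frame $X_i,Y_i,\ep\der_\tau$, the unit normal has components $(\nabla u,-x,-\ep)/W$. They depend only on $x$, so the mean curvature is $\dv(\nabla u/W)=W^{-3}\cM_\ep[u]$, where
\begin{equation}\label{oper}
\cM_\ep[u]=W^2\Delta u-\nabla^2u(\nabla u,\nabla u)-\lan x,\nabla u\ran .
\end{equation}
Thus (\ref{eqpoly}) is the equation $\cM_0[u]=0$. We split the operator as
\[
\cM_\ep[u]=\cC[u]+\Lambda[u]+\ep^2\Delta u,
\]
\[
\cC[u]=|\nabla u|^2\Delta u-\nabla^2u(\nabla u,\nabla u),\qquad
\Lambda[u]=r^2\Delta u-\lan x,\nabla u\ran .
\]
The operator $\cM_\ep$ is odd in $u$ and commutes with the orthogonal group of $\R^n$. Moreover
\begin{equation}\label{scale}
\cM_0[u^\lb](x)=\lb^{-2}\cM_0[u](\lb x),\qquad\mbox{where }u^\lb(x)=\lb^{-2}u(\lb x).
\end{equation}

\begin{Lem}[Comparison]\label{comp}
Let $D\subset\R^n$ be bounded and open, and suppose that $\ep>0$ or $0\notin D$. Let $u,w\in C^2(D)\cap C(\overline D)$ satisfy $\cM_\ep[u]\geq0\geq\cM_\ep[w]$ in $D$ and $u\leq w$ on $\der D$. Then $u\leq w$ in $D$.
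\end{Lem}
{\sc Proof}.
For $\delta>0$, the function $\zeta=(u-w-\delta)_+$ is Lipschitz with compact support in $D$. Put $N(x,\xi)=\xi/\sqrt{|\xi|^2+r^2+\ep^2}$. The divergence form of the inequalities gives
\[
\int_D\lan N(x,\nabla u)-N(x,\nabla w),\nabla\zeta\ran\,dx\leq0.
\]
For $x\in D$, the map $N(x,\cdot)$ is the gradient of a strictly convex function. Hence $\nabla\zeta=0$ a.e., and so $\zeta=0$. $\Box$

\section{Barriers in a half-space}\label{barriers}

From now on $n\geq2$. Since $p^2+p\leq1$, we have $p<2/3$. The first lemma will prescribe the behaviour at infinity.

\begin{Lem}[Outer barriers]\label{outer}
There is $A\geq1$, depending only on $n$, such that for every $\ep\in[0,1]$ the functions
\[
\overline u=x_1\big((A+r^2)^{p/2}+1\big),\qquad\underline u=x_1(r^p-A)
\]
satisfy $\cM_\ep[\overline u]\leq0$ in $\{x_1>0\}$ and $\cM_\ep[\underline u]\geq0$ in $\{x_1>0,\ r^p>A\}$.
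\end{Lem}
{\sc Proof}.
Let $w=x_1f$, where $f$ is a function of $r^2/2$, and denote derivatives in this variable by dots. Then
\[
\nabla w=fe_1+x_1\dot f\,x,\qquad
\lan x,\nabla w\ran=x_1(f+r^2\dot f),\qquad
\Delta w=x_1\big((n+2)\dot f+r^2\ddot f\big),
\]
\[
\nabla^2w(\nabla w,\nabla w)=2\dot f\,w_1\lan x,\nabla w\ran+x_1\dot f\,|\nabla w|^2+x_1\ddot f\,\lan x,\nabla w\ran^2 .
\]
For $x_1>0$ it follows that
\begin{align}
\Lambda[w]&=x_1\big(r^4\ddot f+(n+1)r^2\dot f-f\big),\label{linrad}\\
|\cC[w]|&\leq(n+5)\,x_1\big(|f|+r^2|\dot f|\big)^2\big(|\dot f|+r^2|\ddot f|\big).\label{cubrad}
\end{align}
Let $S=A+r^2$ in the case of $\overline u$, let $S=r^2$ in the case of $\underline u$, and put $\eta=r^2/S\in[0,1]$. By (\ref{linrad}) and (\ref{root}),
\[
\Lambda[x_1S^{p/2}]=-x_1S^{p/2}(1-\eta)\big(1-p(2-p)\eta\big).
\]
This is non-positive, and it vanishes if $S=r^2$. Since $\Lambda[x_1]=-x_1$, we obtain
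\[
\Lambda[\overline u]\leq-x_1,\qquad\Lambda[\underline u]=Ax_1\geq x_1.
\]
In both of the regions considered, $S\geq A$ and
\[
|f|+r^2|\dot f|\leq3S^{p/2},\qquad|\dot f|+r^2|\ddot f|\leq2S^{p/2-1}.
\]
By (\ref{cubrad}), $|\cC[w]|+|\Delta w|\leq C(n)A^{3p/2-1}x_1$ for both functions. As $p<2/3$, this is at most $x_1$ when $A$ is large. $\Box$

\medskip
The function $\underline u$ gives no information near the origin. For that region we need a subsolution which has positive slope at the origin and grows less than quadratically.

\begin{Lem}[Inner barrier]\label{inner}
There is $q\in(0,1)$ such that the function
\[
w=\sqrt{2/q}\;x_1\,(1+3x_1^2+\rho^2)^{q/2}
\]
satisfies $\cM_\ep[w^\lb]\geq0$ in $\{x_1>0\}$ for all $\ep\geq0$ and $\lb>0$.
\end{Lem}
{\sc Proof}.
Let $0<q\leq1$ and $x_1>0$, and set
\[
S=1+3x_1^2+\rho^2,\quad f=\sqrt{2/q}\,S^{q/2},\quad
a=\frac{3x_1^2}{S},\quad b=\frac{\rho^2}{S},\quad K=\frac{qf^2}{S}=2S^{q-1}.
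\]
Since $1/S=1-a-b$, the triple $(a,b,K)$ lies in the compact set
\[
\mathcal K=\{a\geq0,\ b\geq0,\ a+b\leq1,\ 2(1-a-b)\leq K\leq2\},
\]
which does not depend on $q$. Differentiation gives
\[
w_1=f(1+qa),\qquad w_\rho=\frac{qfx_1\rho}{S},\qquad
w_{1\rho}=\frac{qf\rho}{S}\big(1-(2-q)a\big),
\]
\[
w_{11}=\frac{3qfx_1}{S}\big(3-(2-q)a\big),\qquad
w_{\rho\rho}=\frac{qfx_1}{S}\big(1-(2-q)b\big).
\]
By continuity it suffices to work where $\rho>0$. There $(n-2)w_\rho/\rho\geq0$, and therefore
\begin{align*}
\Delta w&\geq w_{11}+w_{\rho\rho}=\frac{qfx_1}{S}\big(10-(2-q)(3a+b)\big)\geq0,\\
\cC[w]&\geq w_\rho^2w_{11}+w_1^2w_{\rho\rho}-2w_1w_\rho w_{1\rho}
=fx_1K\big((1+qa)^2-b(2+q-q^2a)\big).
\end{align*}
Also $r^2/S=a/3+b$ and $\lan x,\nabla w\ran=fx_1(1+qa+qb)$. Hence $\cM_0[w]\geq fx_1G_q(a,b,K)$, where
\begin{align*}
G_q={}&K\big((1+qa)^2-b(2+q-q^2a)\big)\\
&+q\Big(\frac a3+b\Big)\big(10-(2-q)(3a+b)\big)-1-q(a+b).
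\end{align*}
For $q=1$, we have on $\mathcal K$
\begin{align*}
G_1&=K(1+a)^2+(3-K)\,b(3-a)-b^2-(1-a)^2+\frac a3(1-b)\\
&\geq2(1-a-b)+b(3-a-b)-(1-a)+\frac{a^2}3\\
&\geq1-a+\frac{a^2}3\;\geq\;\frac13 .
\end{align*}
By compactness we can fix $q<1$ such that $G_q\geq0$ on $\mathcal K$. Then $\cM_0[w]\geq0$ and $\Delta w\geq0$. Both inequalities pass to $w^\lb$ by (\ref{scale}), and the claim follows. $\Box$

\begin{Rem}{\rm
At the origin the only positive contribution to $G_q$ comes from $w_1^2w_{\rho\rho}$. This term is absent when $n=1$.
}\end{Rem}

\section{Monotonicity of the approximate solutions}\label{approx}

Let $B_R\subset\R^n$ be the open Euclidean ball of radius $R$ centred at the origin, and let $B_R^+=B_R\cap\{x_1>0\}$. For $\ep>0$ and $M\geq0$ we consider the problem
\begin{equation}\label{dirichlet}
\cM_\ep[u]=0\quad\mbox{in }B_R,\qquad u=Mx_1\quad\mbox{on }\der B_R.
\end{equation}
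The linearization of $\cM_\ep$ at $u$ is the elliptic operator
\[
\cL\psi=W^2\Delta\psi-\nabla^2\psi(\nabla u,\nabla u)+\lan V,\nabla\psi\ran,
\qquad V=2\Delta u\,\nabla u-2\nabla^2u\,\nabla u-x,
\]
which has no term of order zero. For a solution $u$ we have
\begin{align}
\cL u_k&=u_k-2x_k\Delta u,\label{Luk}\\
\cL u&=2\cC[u]=2\lan x,\nabla u\ran-2(r^2+\ep^2)\Delta u,\label{Lu}\\
\cL(x_k\psi)&=x_k\cL\psi+2W^2\psi_k-2u_k\lan\nabla u,\nabla\psi\ran+\lan V,e_k\ran\psi.\label{Lprod}
\end{align}
The first identity is the derivative of the equation in $x_k$, the second follows from (\ref{oper}), and the third is the product rule.

\begin{Pro}\label{exist}
Problem (\ref{dirichlet}) has a unique solution $u\in C^\infty(\overline B_R)$. It is odd in $x_1$ and invariant under orthogonal transformations of $x'$. Moreover $0\leq u\leq Mx_1$ in $B_R^+$, and
\begin{equation}\label{bdry}
\nabla u=Me_1+\beta x\quad\mbox{on }\der B_R,
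\end{equation}
where $\beta$ is a function with $0\leq\beta\leq1/2$ on $\der B_R\cap\{x_1\geq0\}$.
\end{Pro}
{\sc Proof}.
We first estimate a smooth solution. The function $w=Mx_1+(r^2-R^2)/4$ has Hessian $I/2$. Since $n\geq2$,
\[
\cM_\ep[w]\geq\tfrac12|\nabla w|^2+r^2-\lan x,\nabla w\ran\geq0.
\]
In the same way, $Mx_1-(r^2-R^2)/4$ is a supersolution. Lemma~\ref{comp} gives $|u-Mx_1|\leq(R^2-r^2)/4$. Hence (\ref{bdry}) holds with $|\beta|\leq1/2$.

At an interior maximum point of $|\nabla u|^2$ we have $\nabla^2u\,\nabla u=0$, so the equation gives $\Delta u=\lan x,\nabla u\ran/W^2$. By (\ref{Luk}), at this point
\[
0\geq\tfrac12\cL|\nabla u|^2\geq|\nabla u|^2-2\lan x,\nabla u\ran\Delta u
\geq|\nabla u|^2\Big(1-\frac{2r^2}{W^2}\Big),
\]
and therefore $|\nabla u|\leq r$. We conclude that $|\nabla u|\leq M+R$ in $B_R$.

For fixed $\ep$ and $R$ the equation is thus uniformly elliptic. The global H\"older gradient estimate and the Schauder estimates \cite[Chapters 13 and 6]{GT} bound all derivatives of $u$, locally uniformly in $M$. So the set of $M\geq0$ for which a smooth solution exists is closed. It contains $0$, and it is open by the implicit function theorem, because the Dirichlet problem for $\cL$ is uniquely solvable. This proves existence.

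Uniqueness follows from Lemma~\ref{comp}, and it implies the symmetries. In particular $u=0$ on $\{x_1=0\}$. Since $\cM_\ep[0]=0$ and $\cM_\ep[Mx_1]=-Mx_1$, comparison gives $0\leq u\leq Mx_1$ in $B_R^+$. The upper bound implies $\beta\geq0$ on the hemisphere. $\Box$

\medskip
Since $u_2$ vanishes on $\{x_2=0\}$, the quotient $v=u_2/x_2$ extends smoothly to $\overline B_R$. By rotational symmetry,
\[
\nabla'u=v\,x'.
\]
The function $v$ is even in $x_2$. Hence $v_2/x_2$ also extends smoothly, and it equals $v_{22}$ on $\{x_2=0\}$.

\begin{Pro}[Monotonicity]\label{monot}
If $M>0$, then the solution of (\ref{dirichlet}) satisfies in $B_R^+$
\begin{equation}\label{three}
u_1>x_1v,\qquad0\leq v\leq\tfrac12,\qquad x_1u_1\geq u.
\end{equation}
\end{Pro}
{\sc Proof}.
We prove the three statements in order.

\smallskip
\noindent{\em Step 1.}
By rotation invariance of $\cM_\ep$, the function
\[
\omega=x_2u_1-x_1u_2=x_2(u_1-x_1v)
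\]
satisfies $\cL\omega=0$. It vanishes on $\{x_2=0\}$, and it equals $Mx_2$ on $\der B_R$ by (\ref{bdry}). The strong maximum principle gives $\omega>0$ in $B_R\cap\{x_2>0\}$, and Hopf's lemma gives $\omega_2>0$ on $B_R\cap\{x_2=0\}$. Since $u_1-x_1v$ is even in $x_2$, it is positive in all of $B_R$.

\smallskip
\noindent{\em Step 2.}
From $u_2=x_2v$ we find
\[
\lan V,e_2\ran=x_2\big(2v\Delta u-2v^2-2\lan\nabla u,\nabla v\ran-1\big).
\]
Insert $u_2=x_2v$ into (\ref{Luk}), use (\ref{Lprod}) and divide by $x_2$. The result is
\begin{equation}\label{Lv}
\cL v+2W^2\,\frac{v_2}{x_2}-4v\lan\nabla u,\nabla v\ran+2(1+v^2)(\Delta u-v)=0,
\end{equation}
which holds in all of $B_R$ by continuity. At an interior minimum point of $v$ we have $\nabla v=0$, $\cL v\geq0$ and $v_2/x_2\geq0$. So (\ref{Lv}) gives $\Delta u\leq v$ there. In the same way, $\Delta u\geq v$ at an interior maximum point.

At any critical point of $v$, the Hessian of $u$ is diagonal with entries $u_{11},v,\ldots,v$. The equation then reads
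\[
W^2\Delta u=u_1^2\big(\Delta u-(n-1)v\big)+v^3\rho^2+x_1u_1+v\rho^2 .
\]
Since $W^2=u_1^2+v^2\rho^2+x_1^2+\rho^2+\ep^2$, this is the same as
\begin{equation}\label{crit}
(W^2-u_1^2)(\Delta u-v)=x_1u_1-v\big((n-1)u_1^2+x_1^2+\ep^2\big).
\end{equation}
At a negative minimum in $B_R^+$, the right-hand side of (\ref{crit}) is at least $x_1(u_1-x_1v)$. This is positive by Step 1, contradicting $\Delta u\leq v$. At a positive maximum in $B_R^+$, formula (\ref{crit}) gives
\[
v\leq\frac{x_1u_1}{u_1^2+x_1^2+\ep^2}\leq\frac12 .
\]
On the boundary of $B_R^+$, we have $v=0$ on the flat part and $v=\beta\in[0,1/2]$ on the hemisphere. Hence $0\leq v\leq1/2$ in $B_R^+$. By Step 1, it follows that $u_1>0$ and $\lan x,\nabla u\ran>0$ in $B_R^+$.

\smallskip
\noindent{\em Step 3.}
Let $h=x_1u_1-u$. It vanishes on $\{x_1=0\}$ and equals $\beta x_1^2\geq0$ on the hemisphere. So it suffices to show that $\cL h<0$ at every critical point of $h$ in $B_R^+$.

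At such a point $u_{11}=0$ and $\nabla'u_1=\nabla'u/x_1$. Put
\[
\Pi=u_1\lan\nabla u,\nabla u_1\ran=\frac{u_1|\nabla'u|^2}{x_1}\geq0,\qquad
\Gamma=2\Pi+\lan x,\nabla u\ran>0.
\]
Formulae (\ref{Luk}) and (\ref{Lprod}) give $\cL(x_1u_1)=2(u_1^2-x_1^2)\Delta u-4\Pi$. Subtracting (\ref{Lu}), we obtain
\begin{equation}\label{Lh}
\cL h=2(u_1^2+r^2+\ep^2-x_1^2)\Delta u-2\Gamma .
\end{equation}
At the same point, rotational symmetry and $u_{11}=0$ yield
\[
\nabla^2u(\nabla u,\nabla u)=2\Pi+|\nabla'u|^2\big(\Delta u-(n-2)v\big).
\]
Using the equation and $v\geq0$, we get
\[
(u_1^2+r^2+\ep^2)\Delta u=\Gamma-(n-2)v|\nabla'u|^2\leq\Gamma .
\]
The coefficient of $\Delta u$ in (\ref{Lh}) is positive, and therefore
\[
\cL h\leq-\frac{2x_1^2\,\Gamma}{u_1^2+r^2+\ep^2}<0.
\]
This completes the proof. $\Box$

\medskip
We now choose the boundary slope to match the barriers. Let $A$ be as in Lemma~\ref{outer} and put $r_1=(A+1)^{1/p}$.

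\begin{Pro}[Uniform estimates]\label{unif}
There is $c=c(n)>0$ with the following property. If $0<\ep\leq1$, $R>r_1$ and $M=R^p$, then the solution of (\ref{dirichlet}) satisfies
\begin{equation}\label{trap}
\underline u\leq u\leq\overline u\quad\mbox{in }B_R^+
\end{equation}
and
\begin{equation}\label{gradbd}
u_1\geq c,\qquad|\nabla'u|\leq\rho/2\quad\mbox{in }B_R.
\end{equation}
\end{Pro}
{\sc Proof}.
The upper bound in (\ref{trap}) follows by comparison in $B_R^+$. Where $r^p\leq A$ we have $\underline u\leq0\leq u$, and comparison in $B_R^+\cap\{r^p>A\}$ gives the rest of the lower bound. In particular, $u\geq x_1$ at the points of $B_R^+$ with $r\geq r_1$.

Let $w$ and $q<1$ be as in Lemma~\ref{inner}. Fix $\lb=\lb(n)$ so large that
\[
\sqrt{2/q}\;\lb^{-1}(1+3\lb^2r_1^2)^{q/2}\leq1,
\]
and set $c=\sqrt{2/q}\,\lb^{-1}\leq1$. Then $cx_1\leq w^\lb\leq x_1$ on the closure of $B_{r_1}^+$. Comparison gives $u\geq w^\lb$ in $B_{r_1}^+$, and so $u\geq cx_1$ in all of $B_R^+$. By (\ref{three}), in $B_R^+$ we have
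\[
u_1\geq u/x_1\geq c,\qquad|\nabla'u|=v\rho\leq\rho/2.
\]
Both estimates extend to $B_R$ by oddness and continuity. $\Box$

\section{The entire solution}\label{limit}

Estimates (\ref{gradbd}) control the approximate solutions as intrinsic graphs, and we take the limit in that form.

\medskip
\noindent{\em Proof of Theorem~\ref{entire}}.
For integers $j>r_1$, let $u^{(j)}$ be the solution of Proposition~\ref{unif} with $R=j$ and $\ep=1/j$.

\smallskip
\noindent{\em Step 1: a smooth limit graph.}
The function $u^{(j)}$ vanishes on $\{x_1=0\}$ and satisfies $u_1^{(j)}\geq c$. Hence the relation
\[
u^{(j)}\big(\phi^{(j)}(x',\tau),x'\big)=\tau
\]
defines a smooth function $\phi^{(j)}$ on $\{\rho<j/2,\ |\tau|<cj/2\}$. By (\ref{gradbd}),
\[
\phi^{(j)}(x',0)=0,\qquad0<\der_\tau\phi^{(j)}\leq\frac1c,\qquad
|\nabla'\phi^{(j)}|\leq\frac\rho{2c}.
\]
A subsequence converges locally uniformly to a function $\phi$ on $\R^{n-1}\times\R$. Regard these functions as defined on subsets of $\W$ and independent of $y$. The intrinsic graph of $\phi^{(j)}$ is an open part of $\{\tau=u^{(j)}(x)\}$, which is minimal for $g_{1/j}$. So $\phi^{(j)}$ solves (\ref{grapheq}) with $\ep=1/j$. Theorem~\ref{ccm}, applied on bounded open sets, shows that $\phi$ is $C^\infty$.

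The upper bound in (\ref{trap}) passes to the limit as
\begin{equation}\label{nontriv}
|\tau|\leq|\phi|\big((A+\phi^2+\rho^2)^{p/2}+1\big).
\end{equation}
Thus $\phi\neq0$ when $\tau\neq0$, and $\phi(x',\tau)\to\pm\infty$ as $\tau\to\pm\infty$. Dividing (\ref{nontriv}) by $|\tau|$ and letting $\tau\to0$, we also get $\der_\tau\phi(0,0)>0$.

\smallskip
\noindent{\em Step 2: strict monotonicity.}
Equation (\ref{grapheq}) can be written as
\[
\sum_{\alpha,\gamma}\bigg(\delta_{\alpha\gamma}-\frac{Z_\alpha\phi\,Z_\gamma\phi}{1+|Z\phi|^2}\bigg)Z_\alpha Z_\gamma\phi=0.
\]
For functions of $(x',\tau)$, this is a quasilinear equation whose coefficients are smooth in $(x',\phi,\nabla\phi,\ep)$ and do not depend explicitly on $\tau$. Its principal symbol at $(\xi',\xi_\tau)$ is at least
\[
\frac{|\xi'|^2+(\phi^2+\rho^2+\ep^2)\,\xi_\tau^2}{1+|Z\phi|^2}.
\]
By Step 1, $\phi^2+\rho^2>0$ on the connected set $D=(\R^{n-1}\times\R)\setminus\{0\}$. So on each compact subset of $D$, the equations for $\phi^{(j)}$ are elliptic uniformly in $j$. By the interior estimates of \cite[Chapters 13 and 6]{GT}, the convergence is smooth on compact subsets of $D$. In particular, $\phi$ solves (\ref{grapheq}) in $D$ with $\ep=0$.

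Differentiating in $\tau$, we see that $\der_\tau\phi\geq0$ solves a homogeneous linear elliptic equation with smooth coefficients in $D$. It does not vanish identically, so it is positive in $D$ by the strong maximum principle. By Step 1 it is positive at the origin too.

\smallskip
\noindent{\em Step 3: the function $u$.}
It follows that $(x',\tau)\mapsto(\phi(x',\tau),x')$ is a diffeomorphism onto $\R^n$. Define $u\in C^\infty(\R^n)$ by $u(\phi(x',\tau),x')=\tau$. For $(x',\tau)\in D$, implicit differentiation shows that the derivatives of $u^{(j)}$ at $(\phi^{(j)}(x',\tau),x')$ converge to those of $u$ at $(\phi(x',\tau),x')$. Therefore
\[
\cM_0[u]=0\quad\mbox{and}\quad u_1\geq c
\]
outside the origin, and everywhere by continuity. The function $u$ has the symmetries of $u^{(j)}$. It satisfies $\underline u\leq u\leq\overline u$ in $\{x_1>0\}$, which gives (\ref{asymp}). From (\ref{three}) we obtain
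\begin{equation}\label{limthree}
0\leq x_1u_\rho\leq\rho u_1,\qquad u\leq x_1u_1\qquad\mbox{in }\{x_1>0\}.
\end{equation}

\smallskip
\noindent{\em Step 4: uniqueness and the gradient bound.}
Let $w$ and $\tilde w$ be any two $C^2$ solutions of (\ref{eqpoly}) that satisfy (\ref{asymp}), and let $\lb>1$. Both vanish on $\{x_1=0\}$. Since $\lb^{p-1}<1$, for $x_1>0$ and $r$ large we have
\[
w^\lb\leq x_1(\lb^{p-1}r^p+C)\leq x_1(r^p-C)\leq\tilde w.
\]
By (\ref{scale}) and Lemma~\ref{comp} in large half-balls,
\begin{equation}\label{slide}
w^\lb\leq\tilde w\quad\mbox{in }\{x_1>0\}.
\end{equation}
Letting $\lb\to1$ and exchanging the two solutions gives $w=\tilde w$ in this half-space. The other half-space is treated by odd reflection, and uniqueness follows.

Finally, take $w=\tilde w=u$ in (\ref{slide}) and differentiate at $\lb=1$. This gives $x_1u_1+\rho u_\rho\leq2u$ in $\{x_1>0\}$. By the second inequality of (\ref{limthree}), it follows that $\rho u_\rho\leq x_1u_1$. Multiplying this by the first inequality of (\ref{limthree}), we get $u_\rho^2\leq u_1^2$ where $x_1\rho>0$. By symmetry and continuity, $|\nabla'u|\leq u_1$ in $\R^n$. $\Box$

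\section{The Bernstein problem and applications}\label{applications}

{\em Proof of Theorem~\ref{main}}.
Let $u$ be given by Theorem~\ref{entire}, and put
\[
F(x,y,\tau)=u(x)-\tau,\qquad\Sigma=\{F=0\}.
\]
Since $X_1F=u_1\geq c$, every integral line of $X_1$ meets $\Sigma$ exactly once, and transversally. So $\Sigma$ is the intrinsic graph of a smooth function $\phi$ on all of $\W$, and it has no characteristic points. The field
\begin{equation}\label{normal}
\nu=\frac{\nabla_HF}{|\nabla_HF|}=\sum_{i=1}^n\frac{u_iX_i-x_iY_i}{\sqrt{|\nabla u|^2+r^2}}
\end{equation}
is smooth on $\H^n$, and it has zero divergence by (\ref{eqdiv}). By Lemma~\ref{calib}, the subgraph $\{x_1<\phi\}=\{F<0\}$ is a minimizer. This is property 1.

In standard coordinates, $\Sigma$ is the graph of $U(x,y)=2u(x)-\lan x,y\ran$, which gives property 2. The function $\phi$ does not depend on $y$, and (\ref{mono}) gives
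\[
0<\der_\tau\phi=\frac1{u_1}\leq\frac1c,\qquad|\nabla'\phi|=\frac{|\nabla'u|}{u_1}\leq1.
\]
This is property 3. Lastly, $\delta_{1/\lb}\Sigma=\{\tau=u^\lb(x)\}$, and $u^\lb\to0$ locally uniformly by (\ref{asymp}), because $p<1$. This is property 4. $\Box$

\medskip
By property 2, $\Sigma$ is neither a vertical hyperplane nor a vertical cylinder. Corollary~\ref{bern} follows, the case $n=1$ being the theorem of \cite{BSV}.

In low dimensions, Euclidean area-minimizing boundaries satisfy interior curvature estimates. The analogous statement for transverse hypersurfaces fails already in $\H^2$. For horizontal tangent vectors $\xi,\xi'$, the horizontal second fundamental form is $\mathrm{II}(\xi,\xi')=\lan\xi\nu,\xi'\ran$, where $\xi$ differentiates the components of $\nu$ in the left invariant frame.

\begin{Cor}[Failure of curvature estimates]
For $n\geq2$ there are smooth entire perimeter-minimizing intrinsic graphs through the origin of $\H^n$ for which the symmetric and skew parts of $\mathrm{II}$ at the origin are both arbitrarily large.
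\end{Cor}
{\sc Proof}.
The hypersurfaces $\delta_{1/\lb}\Sigma$ are smooth entire minimizing intrinsic graphs through the origin. Since $u$ vanishes on $\{x_1=0\}$, their horizontal normal at the origin is $X_1$. Formula (\ref{normal}) for $u^\lb$ gives there
\[
\mathrm{II}(X_2,Y_2)=-\lb/u_1(0),\qquad\mathrm{II}(Y_2,X_2)=0.
\]
Let $\lb\to+\infty$. $\Box$

\begin{Cor}[Other stratified groups]
Let $\G$ be a stratified group with a scalar product on its first layer $V_1$. Suppose that there is a homomorphism $\pi:\G\to\H^n$, with $n\geq2$, whose differential maps $V_1$ onto the horizontal layer, isometrically on the orthogonal complement of its kernel in $V_1$. Then $\G$ contains a smooth entire perimeter-minimizing intrinsic graph that is not a vertical hyperplane. This applies to every group of Heisenberg type other than $\H^1$, and to every free stratified group of rank at least four and step at least two.
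\end{Cor}
{\sc Proof}.
Choose an orthonormal basis of $V_1$ consisting of lifts $\tilde X_i,\tilde Y_i$ of $X_i,Y_i$ and of vectors in the kernel of $d\pi$. Let $\tilde F=F\circ\pi$. Then $\tilde X_1\tilde F\geq c$, so $\{\tilde F=0\}$ is a smooth entire intrinsic graph in the direction $\tilde X_1$. The components of $\nabla_H\tilde F/|\nabla_H\tilde F|$ are those of $\nu$ composed with $\pi$, together with zeros. This field therefore has zero divergence, and Lemma~\ref{calib} applies. The graph is not invariant under the commutator subgroup of $\G$, because $\pi$ maps that subgroup onto the $t$-axis. Hence it is not a vertical hyperplane.

For a group of Heisenberg type, take the quotient by a hyperplane of the centre, which is $\H^n$ with $2n=\dim V_1$. For a free group, send four vectors of an orthonormal basis of $V_1$ to $X_1,X_2,Y_1,Y_2$ and the others to zero. $\Box$

\begin{Rem}{\rm
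The intrinsic gradient of $\phi$ is unbounded. Indeed $Y_2\phi=x_2/u_1$, while (\ref{asymp}) gives $u_1\leq r^p+C$ on $\{x_1=0\}$. So our construction does not decide whether entire minimizing graphs with bounded intrinsic gradient are vertical hyperplanes when $n\geq2$.
}\end{Rem}

\begin{thebibliography}{99}

\bibitem{AY} G. Antonelli, R. Young, {\em Area of H\"older curves and coarea formula on the Heisenberg group}, arXiv:2605.15987 (2026).

\bibitem{BSV} V. Barone Adesi, F. Serra Cassano, D. Vittone, {\em The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations}, Calc. Var. Partial Differential Equations {\bf 30} (2007), 17--49.

\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, {\em Minimal cones and the Bernstein problem}, Invent. Math. {\bf 7} (1969), 243--268.

\bibitem{CCM} L. Capogna, G. Citti, M. Manfredini, {\em Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\H^n$, $n>1$}, J. Reine Angew. Math. {\bf 648} (2010), 75--110.

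\bibitem{CKL1} W.-C. Chen, W.-T. Kao, C.-K. Lien, {\em The isoperimetric inequality in higher-dimensional Heisenberg groups}, arXiv:2610.03905 (2026).

\bibitem{CKL2} W.-C. Chen, W.-T. Kao, C.-K. Lien, {\em The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632 (2026).

\bibitem{CHMY} J.-H. Cheng, J.-F. Hwang, A. Malchiodi, P. Yang, {\em Minimal surfaces in pseudohermitian geometry}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 4} (2005), 129--177.

\bibitem{CHY} J.-H. Cheng, J.-F. Hwang, P. Yang, {\em Existence and uniqueness for $p$-area minimizers in the Heisenberg group}, Math. Ann. {\bf 337} (2007), 253--293.

\bibitem{DGN} D. Danielli, N. Garofalo, D.-M. Nhieu, {\em A notable family of entire intrinsic minimal graphs in the Heisenberg group which are not perimeter minimizing}, Amer. J. Math. {\bf 130} (2008), 317--339.

\bibitem{DGNP} D. Danielli, N. Garofalo, D.-M. Nhieu, S. D. Pauls, {\em The Bernstein problem for embedded surfaces in the Heisenberg group $\H^1$}, Indiana Univ. Math. J. {\bf 59} (2010), 563--594.

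\bibitem{FSSC} B. Franchi, R. Serapioni, F. Serra Cassano, {\em Regular submanifolds, graphs and area formula in Heisenberg groups}, Adv. Math. {\bf 211} (2007), 152--203.

\bibitem{GR} M. Galli, M. Ritor\'e, {\em Area-stationary and stable surfaces of class $C^1$ in the sub-Riemannian Heisenberg group $\H^1$}, Adv. Math. {\bf 285} (2015), 737--765.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, second edition, Springer, 1983.

\bibitem{GPV} G. Giovannardi, A. Pinamonti, S. Verzellesi, {\em Curvature estimates for minimal hypersurfaces in the Heisenberg group}, preprint (2024).

\bibitem{HRR} A. Hurtado, M. Ritor\'e, C. Rosales, {\em The classification of complete stable area-stationary surfaces in the Heisenberg group $\H^1$}, Adv. Math. {\bf 224} (2010), 561--600.

\bibitem{Mag} V. Magnani, {\em Blow-up of regular submanifolds in Heisenberg groups and applications}, Cent. Eur. J. Math. {\bf 4} (2006), 82--109.

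\bibitem{MSV} R. Monti, F. Serra Cassano, D. Vittone, {\em A negative answer to the Bernstein problem for intrinsic graphs in the Heisenberg group}, Boll. Unione Mat. Ital. (9) {\bf 1} (2008), 709--727.

\bibitem{NS} S. Nicolussi Golo, F. Serra Cassano, {\em The Bernstein problem for Lipschitz intrinsic graphs in the Heisenberg group}, Calc. Var. Partial Differential Equations {\bf 58} (2019), article 141.

\bibitem{Pau} S. D. Pauls, {\em Minimal surfaces in the Heisenberg group}, Geom. Dedicata {\bf 104} (2004), 201--231.

\bibitem{Sim} L. Simon, {\em Entire solutions of the minimal surface equation}, J. Differential Geom. {\bf 30} (1989), 643--688.

\end{thebibliography}
\end{document}
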